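\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[centering, margin=1.02in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The sixth moment of the Riemann zeta function up to a factor of sixteen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Riemann hypothesis, a proof of which was recently announced, implies
\[
\int_0^T|\zeta(\tfrac12+it)|^6\,dt\le (660+o(1))\,\frac{a_3}{9!}\,T(\log T)^9 .
\]
Conrey and Ghosh conjectured an asymptotic formula with $42$ in place of $660$. We also improve
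the constant in Harper's upper bound for all higher moments. The main ingredient is an exact
formula expressing zeta as an integral of short Dirichlet polynomials against bounded multipliers.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about the Riemann zeta function is to determine the size of the moments
\[
M_k(T):=\int_0^T|\zeta(\tfrac12+it)|^k\,dt .
\]
The first even moment without a known asymptotic formula is the sixth. Conrey and Ghosh \cite{CG}
conjectured that
\begin{equation}\label{eq:CG}
M_6(T)\sim 42\,\frac{a_3}{9!}\,T(\log T)^9,\qquad\text{where}\qquad
a_k:=\prod_p\Big(1-\frac1p\Big)^{k^2}\sum_{r\ge0}\frac{d_k(p^r)^2}{p^r}.
\end{equation}

De Faveri and Pandey \cite{dFP} recently proved that $M_6(T)\ll_\varepsilon T^{5/4-1/60+\varepsilon}$,
lowering the exponent $5/4$ that comes from Heath-Brown's twelfth moment \cite{HB}. Since then, a
proof of the Riemann hypothesis (RH) has been announced, together with a formal verification; see
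\cite{RH} and \cite{Pintz}. By Harper's refinement \cite{Harper} of the work of Soundararajan
\cite{Sound}, RH gives the correct order of magnitude
\begin{equation}\label{eq:harper}
M_{2k}(T)\ll_k T(\log T)^{k^2}.
\end{equation}
What then remains is the constant. For the sixth moment we determine it up to a factor smaller
than $16$.

\begin{theorem}[Sixth moment bound]\label{thm:sixth}
Assume RH. As $T\to\infty$, we have
\[
\int_0^T|\zeta(\tfrac12+it)|^6\,dt\le (660+o(1))\,\frac{a_3}{9!}\,T(\log T)^9 .
\]
\end{theorem}

A simpler form of the argument applies to all higher moments, and gives a new proof of
\eqref{eq:harper} for them.

\begin{theorem}[General moment bound]\label{thm:general}
Assume RH. For each real $k\ge3$, as $T\to\infty$ we have
\[
M_{2k}(T)\le\big(\exp(e^{3k/2})+o(1)\big)\,a_kT(\log T)^{k^2}.
\]
\end{theorem}

Granting the proof described in \cite{RH}, both theorems are unconditional. We have not checked
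that proof and use only its conclusion, so we keep RH in the statements.

\subsection{On the constant in the sixth moment}

Harper's argument gives a constant of the shape $\exp(e^{O(k)})$ in \eqref{eq:harper}. Tingyu Tao
\cite{Tao} optimized it to about $\exp(e^{18.63k})$, an expression which exceeds $10^{10^{23}}$ at
$k=3$. We know of no earlier upper bound for $M_6(T)$ that is numerically comparable with
\eqref{eq:CG}.

Lower bounds are in a much better state. Following work of Durkan and Page \cite{DP}, Wang
\cite{Wang} obtained the constant $41.8$ unconditionally. With Theorem \ref{thm:sixth}, this shows
on RH that for all large $T$,
\[
41.8<\frac{9!\,M_6(T)}{a_3T(\log T)^9}<661 .
\]

We do not prove \eqref{eq:CG}, which is known to follow from a conjecture on ternary additive
divisor sums \cite{Ng}. Our arithmetic input is the twisted fourth moment of Bettin, Bui, Li and
Radziwi{\l}{\l} \cite{BBLR}, which extends that of Hughes and Young \cite{HY} to twists of length
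$T^{1/4-\varepsilon}$. It lets us evaluate the mean square of some parts of $\zeta^3$. One part is
left over, which we call the central term, and for it we obtain only an upper bound.

\subsection{Short Dirichlet polynomials with bounded multipliers}

The key ingredient is an identity of the form
\begin{equation}\label{eq:key}
\zeta(s)=\Theta_8(s)B(s)+\int_8^\infty\Theta_m(s)S_m(s)\,dm
\qquad(s=\tfrac12+it,\ T\le t\le2T).
\end{equation}
Here $B$ and $S_m$ are Dirichlet polynomials of length less than $T^{1/4}$, and $S_m$ is on average
superexponentially small in $m$. The factor $\Theta_m$ is $\zeta$ with the primes up to $T^{1/m}$
smoothly removed. Soundararajan's inequality \cite{Sound} states that
$|\Theta_m|\le(1+o(1))e^{3m/4}$ on RH. So \eqref{eq:key} and the triangle inequality take the place of
Harper's partition of $[T,2T]$, and the resulting constants can be computed by hand.

Several of the ideas have precedents. Radziwi{\l}{\l} \cite{Rad} combined RH with twisted fourth
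moments to bound moments slightly beyond the fourth. Formula \eqref{eq:key} is a smooth analogue of
the way Erd\H{o}s \cite{Erdos} and Shiu \cite{Shiu} split an integer according to its small prime
factors. The determinants used below are modelled on the Schur function approach to moments of
characteristic polynomials \cite{BG}, and the normalization \eqref{eq:R} on Bernstein's operators
\cite[\S I.5, Example 29]{Mac}. No result on symmetric functions is needed.

\subsection{Notation}

Throughout, $L=\log T$ and $s=\frac12+it$ with $t\in[T,2T]$. Limits are taken as $T\to\infty$ unless
stated otherwise. We call a quantity negligible if it is $O(T^{-A})$ for all $A$. We fix a smooth
$\Phi\ge0$ supported in $[1,2]$ with $\int\Phi=1$, and put
\[
\langle X,Y\rangle_T:=\frac1{a_3TL^9}\int X(s)\overline{Y(s)}\,\Phi(t/T)\,dt,\qquad
\|X\|_T^2:=\langle X,X\rangle_T .
\]
Thus \eqref{eq:CG} predicts that $\|\zeta^3\|_T^2\to42/9!=1/8640$. We write $e_z(u)=e^{-zu}$,
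$D_mv(u)=v(mu)$ and $\tilde g(\alpha)=\int_\R g(c)e^{\alpha c}\,dc$. The symbol $\int_{(\sigma)}$
denotes integration along the line of real part $\sigma$, \emph{divided by $2\pi i$}, so that
$g(c)=\int_{(\sigma)}\tilde g(\alpha)e^{-\alpha c}\,d\alpha$. RH is assumed from now on.

\section{Sketch of the proof}

For a smooth function $G$, let $\zeta_G=\sum_nG(\log n/L)n^{-s}$, and consider the determinants
\[
[G_1,G_2,G_3]=\det\big(\zeta_{G_i^{(j-1)}}\big)_{i,j\le3}.
\]
With $x=4c-2$ we have $[1,x,x^2]=128\,\zeta^3$. One expects the mean square of $[G_1,G_2,G_3]$ to be
the Gram determinant of $G_1,G_2,G_3$ in $L^2(0,1)$, and this would give \eqref{eq:CG}. The twisted
fourth moment proves it when one $G_i$ is supported in $c<1/4$. The functional equation then proves
it when one $G_i$ is supported in $c>3/4$. So at a known cost we may replace $x$ and $x^2$ by
functions $G_1,G_2$ which are locally constant outside $[1/4,3/4]$. This leaves the central term
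\[
[1,G_1,G_2]=\zeta\cdot Q,\qquad Q=\zeta_{G_1'}\zeta_{G_2''}-\zeta_{G_1''}\zeta_{G_2'} .
\]
The gain is that $Q$ lives on half of $[0,1]$, which reduces its mean square by a factor of about $2^4$.

To handle the remaining factor, write $\zeta=\Theta_mF_m$, where $F_m$ is a smoothed Euler product
over $p\le T^{1/m}$. Let $B_m$ be the Dirichlet series of $F_m$, smoothly truncated at
$T^{1/4-1/m}$. Then $B_m/F_m\to1$ as $m\to\infty$, so
\[
1=\frac{B_8}{F_8}+\int_8^\infty\frac{S_m}{F_m}\,dm,\qquad
S_m=\partial_mB_m-B_m\,\partial_m\log F_m .
\]
Multiplying by $\zeta$ gives \eqref{eq:key}. The polynomial $S_m$ has length $T^{1/4}$, since
$\log F_m$ has length $T^{1/m}$. It would vanish without the truncation, so it is supported on large
integers with only small prime factors, and these are rare.

It remains to compute the twisted fourth moments $\|QS_m\|_T$. We let the truncation depend on the
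shifts of the two zeta factors in $Q$, in such a way that these moments factor exactly into a Gram
determinant and a norm attached to $S_m$. After Cauchy--Schwarz in $m$, the latter is evaluated by
Plancherel's theorem.

\section{Preliminary lemmas}

A \emph{weight} is a bounded, piecewise continuous, exponentially decaying function
$v:[0,\infty)\to\mathbb C$ with $\ell(v):=2+\sup_{u>0}|v(u)-v(0)|/u<\infty$. Define
\[
E(v):=\exp\int_0^\infty\big(v(u)-v(0)e^{-u}\big)\frac{du}u .
\]
By linearity and Frullani's integral,
\begin{equation}\label{eq:E}
E(v+v')=E(v)E(v'),\qquad E(e_z)=1/z\quad(\Re z>0),\qquad E(D_mv)=m^{-v(0)}E(v).
\end{equation}
Splitting the integral at $u=1/\ell(v)$ shows that
\begin{equation}\label{eq:Epoly}
|E(v)|^{\pm1}\le\ell(v)^{O_C(1)}\qquad\text{if }|v|\le Ce_1 .
\end{equation}
This bound justifies the contour shifts below. To $v$ we attach the formal Dirichlet series
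\[
F_v(s):=\exp\Big(\sum_{n\ge2}\frac{\Lambda(n)}{\log n}\,v\Big(\frac{\log n}L\Big)n^{-s}\Big)
=\sum_{n\ge1}b_v(n)n^{-s}.
\]
It converges absolutely if $v$ has compact support, and $F_{e_z}$ is the series of $\zeta(s+z/L)$.
The function $b_v$ is multiplicative, and $|v|\le V$ implies $|b_v|\le b_V$.

\begin{lemma}[Euler products]\label{lem:euler}
Let $v$ be a weight. Suppose that $c_p=1+v(\log p/L)/p+O(p^{-3/2})$ uniformly in $T$, and that
$c_p\to c_p^\circ$ for each prime $p$. Then
\[
L^{-v(0)}\prod_pc_p\to E(v)\prod_p(1-1/p)^{v(0)}c_p^\circ .
\]
\end{lemma}

\begin{proof}
Divide by $\zeta(1+1/L)^{v(0)}$, and note that $\sum_p(v-v(0)e_1)(\log p/L)/p\to\log E(v)$ by Mertens'
theorem.
\end{proof}

The weight that matters most is
\[
w(u):=e^{-u/2}\max(1-u,0).
\]
We put $w_m:=D_mw$ and $\Theta_m(s):=\zeta(s)/F_{w_m}(s)$.

\begin{lemma}[Soundararajan's inequality]\label{lem:sound}
We have $\Theta_m(s)\ll e^{3m/4}$ uniformly for $m\ge1$, and $|\Theta_m(s)|\le(1+o(1))e^{3m/4}$ for
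each fixed $m\ge1$.
\end{lemma}

\begin{proof}
The main Proposition of \cite{Sound} states that for $2\le X\le T^2$ and $\lambda\ge0.4912\ldots$,
\[
\log|\zeta(s)|\le\Re\sum_{2\le n\le X}\frac{\Lambda(n)}{n^{s+\lambda/\log X}\log n}\frac{\log(X/n)}{\log X}
+\frac{1+\lambda}2\frac{\log T}{\log X}+O\Big(\frac1{\log X}\Big).
\]
Take $\lambda=1/2$ and $X=T^{1/m}$. If $T^{1/m}<2$, then $\Theta_m=\zeta\ll T\le e^{3m/4}$.
\end{proof}

Expanding the exponential in $w$ gives, with $\gamma$ Euler's constant,
\begin{equation}\label{eq:series}
\log E(w)=\gamma-1+\sum_{j\ge1}\frac{(-1/2)^j}{j\,(j+1)!},\qquad
\log E(w^2e_{-\kappa})=\gamma-\frac32+\sum_{j\ge1}\frac{2(\kappa-1)^j}{j\,(j+2)!}.
\end{equation}
In particular,
\begin{equation}\label{eq:values}
0.52<E(w)<0.5202,\qquad E(w^2)<0.2955,\qquad E(w^2e_{-6})<29.9 .
\end{equation}

\begin{lemma}[Fourier decay]\label{lem:decay}
For real $\tau$ we have $|E(we_{i\tau})|^2\le E(w)^2/(1+\tau^2/9)$.
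\end{lemma}

\begin{proof}
We need $2\int_0^1w(u)(1-\cos\tau u)\,du/u\ge\log(1+\tau^2/9)$. Since $\int uw>0.13$ and
$\int u^3w<0.036$, the left side is at least $0.13\tau^2-0.003\tau^4$. This is at least $\tau^2/9$ for
$\tau^2\le6$. For $6\le\tau^2\le25$ it exceeds $\log3+(\tau^2-18)/27\ge\log(1+\tau^2/9)$, as one checks
at the two endpoints.

For $|\tau|\ge5$, let $d(u)=(w(u)-e^{-3u})/u$. The claim is that $\int_0^\infty d(u)(1-\cos\tau u)\,du\ge0$.
On $[0,1]$ we have
\[
e^{u/2}d'(u)=\frac12-\int_{1/2}^3re^{-(r-1/2)u}\,dr\le4e^{-5/2}-1<0 .
\]
So $d$ decreases from $3/2$ to $-e^{-3}$ and then increases to $0$, with total variation less than $1.6$.
Hence $|\int d(u)\cos\tau u\,du|\le0.32$, while $\int d=\log(3E(w))>0.44$.
\end{proof}

In the proof of Theorem \ref{thm:sixth} we use \eqref{eq:harper} only to pass to limits, so its
constant plays no role. Together with the Poisson integral formula (and a trivial bound for
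$|\alpha|>T$), it gives
\begin{equation}\label{eq:shifted}
\int_T^{2T}|\zeta(s+\alpha/L)|^6\,dt\ll(2+|\alpha|)^{O(1)}TL^9\qquad(0\le\Re\alpha\le2).
\end{equation}

\begin{lemma}[Crude bound]\label{lem:crude}
Let $V\ge0$ be a weight with $V(0)=1$, and let $m\ge1$. Let $A$ be a Dirichlet polynomial of length at
most $T^{1/4}$ whose coefficients are bounded by $b_{D_mV}(n)$. Then for $0\le\Re\alpha_j\le2$,
\[
\|\zeta(s+\alpha_1/L)\zeta(s+\alpha_2/L)A(s)\|_T\ll_V(2+|\alpha_1|+|\alpha_2|)^{O(1)} .
\]
\end{lemma}

\begin{proof}
We have $V(u)^2\le1+O(ue^{-\eta u})$ for some $\eta>0$. So $\sum_{p\le T}V(m\log p/L)^2/p\le\log L+O(1)$
uniformly in $m$. The mean value theorem gives
$\int_T^{2T}|A|^6\ll T\sum_{n\le T}b_{3D_mV}(n)^2/n\ll TL^9$. Now apply H\"older's inequality and
\eqref{eq:shifted}.
\end{proof}

For real $G\in C_c^\infty(\R)$, let $\zeta_G(s):=\sum_nG(\log n/L)n^{-s}$. Up to a negligible
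contribution from the pole of $\zeta$,
\begin{equation}\label{eq:zetaG}
\zeta_G(s)=\int_{(\sigma)}\tilde G(\alpha)\zeta(s+\alpha/L)\,d\alpha\qquad(0\le\sigma\le2).
\end{equation}
By Poisson summation, $\zeta_G$ is negligible if $G=0$ near $[0,1]$, and $\zeta_G-\zeta$ is negligible
if $G=1$ near $[0,1]$. We therefore allow any smooth real $G$, cutting it off away from $[0,1]$, and
we omit negligible errors. Define the alternating multilinear brackets
\[
[G_1,\dots,G_r]:=\det\big(\zeta_{G_i^{(j-1)}}\big)_{i,j\le r}.
\]
Expanding along the first row gives
\begin{equation}\label{eq:expand}
[1,G_1,G_2]=\zeta\cdot[G_1',G_2'].
\end{equation}

\begin{lemma}[Reflection]\label{lem:reflect}
Let $\check G(c)=G(1-c)$ and $\chi(s)=\zeta(s)/\zeta(1-s)$. Then
\[
\big\|[G_1,G_2,G_3]+\chi^3\,\overline{[\check G_1,\check G_2,\check G_3]}\big\|_T\to0 .
\]
\end{lemma}

\begin{proof}
For fixed real $\tau$, the functional equation and Stirling's formula give
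$\zeta(s+i\tau/L)=(e^{-i\tau}+o(1))\chi(s)\overline{\zeta(s+i\tau/L)}$. Insert this in \eqref{eq:zetaG}
with $\sigma=0$. By \eqref{eq:shifted} and dominated convergence, $\zeta_G$ has sixth moment $O(TL^9)$
and $\zeta_G-\chi\overline{\zeta_{\check G}}$ has sixth moment $o(TL^9)$. The lemma follows from
H\"older's inequality, the sign coming from the column of first derivatives.
\end{proof}

\section{Twisted fourth moments}

For $\alpha=(\alpha_1,\alpha_2)$ let $\sigma_\alpha(n)=\sum_{n_1n_2=n}n_1^{-\alpha_1/L}n_2^{-\alpha_2/L}$,
with $\sigma_\alpha=0$ off the integers. Writing $h_p$ for the $p$-part of $h$, put
\[
\cZ_{h,k}(\alpha;\beta):=\prod_{i,j\le2}\zeta\Big(1+\frac{\alpha_i+\beta_j}L\Big)
\prod_p\bigg(\prod_{i,j\le2}\big(1-p^{-1-(\alpha_i+\beta_j)/L}\big)
\sum_{r\ge0}\frac{\sigma_\alpha(p^r/h_p)\sigma_\beta(p^r/k_p)}{p^r}\bigg).
\]
A \emph{swap} replaces a pair $(\alpha_i,\beta_j)$ by $(-\beta_j,-\alpha_i)$. There are six ways to make
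zero, one or two disjoint swaps, up to the order of the entries. We denote the results by
$(\alpha^*;\beta^*)$, and let $\omega^*$ be the sum of the $\alpha_i+\beta_j$ that were swapped.

\begin{lemma}[{\cite[Theorem 1.1]{BBLR}}]\label{lem:BBLR}
Let $A,B$ be Dirichlet polynomials of length $T^\vartheta$ with coefficients $A_n,B_n\ll_\varepsilon n^\varepsilon$,
and let $\alpha_j,\beta_j\ll1$. Then
\begin{multline*}
\int\prod_{j\le2}\zeta\Big(s+\frac{\alpha_j}L\Big)\zeta\Big(1-s+\frac{\beta_j}L\Big)\cdot A(s)\overline{B(s)}\,\Phi\Big(\frac tT\Big)dt\\
=\sum_{(\alpha^*;\beta^*)}\sum_{h,k}A_h\overline{B_k}\,\cZ_{h,k}(\alpha^*;\beta^*)
\int\Big(\frac t{2\pi}\Big)^{-\omega^*/L}\Phi\Big(\frac tT\Big)dt
+O_\varepsilon\big(T^{\frac12+2\vartheta+\varepsilon}+T^{\frac34+\vartheta+\varepsilon}\big).
\end{multline*}
\end{lemma}

We apply this to superpositions of the series $F_v$. A \emph{packet} is a complex measure $\mu$,
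independent of $T$, on a family of weights $v$ with $v(0)=1$ and $|v|\le V$. Here $V\ll e_3$ is a weight
with $V(0)=1$, and we require $\int\ell(v)^j\,d|\mu|<\infty$ for all $j$. For $\Re\alpha_1=1$ and
$\Re\alpha_2=2$, define
\begin{equation}\label{eq:R}
R_\alpha(v):=\frac{F_v(s)}{E(ve_{-\alpha_1})E(ve_{-\alpha_2})}.
\end{equation}
We say that $\mu$ has \emph{length} $\vartheta$ if the series $\int R_\alpha\,d\mu$, integrated
coefficientwise, is supported on $n\le T^\vartheta$ for all $\alpha$ and $T$. A \emph{test function} is a
real $g$ such that $g(c)e^{\sigma c}$ is Schwartz for all real $\sigma$. For test functions $g_1,g_2$, put
\[
X(g_1,g_2;\mu):=\int_{(1)}\int_{(2)}\tilde g_1(\alpha_1)\tilde g_2(\alpha_2)(\alpha_1-\alpha_2)\,
\zeta\Big(s+\frac{\alpha_1}L\Big)\zeta\Big(s+\frac{\alpha_2}L\Big)\Big(\int R_\alpha\,d\mu\Big)d\alpha_2\,d\alpha_1 .
\]

\begin{proposition}[Mean values of packets]\label{prop:mean}
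Let $\mu,\mu'$ be packets of length $\vartheta<1/4$, and let $g_i,f_j$ be test functions. Then
\[
\big\langle X(g_1,g_2;\mu),X(f_1,f_2;\mu')\big\rangle_T\to
\iint E(v\overline{v'})\det(K_{ij})_{i,j\le2}\,d\mu(v)\,\overline{d\mu'(v')},
\]
where
\begin{equation}\label{eq:K}
K_{ij}=\int_0^1g_if_j+\int_{(i)}\int_{(j)}\tilde g_i(a)\tilde f_j(b)\,\frac{\varrho(a,b)-1}{a+b}\,db\,da,
\qquad \varrho(a,b)=\frac{E(\overline{v'}e_a)E(ve_b)}{E(ve_{-a})E(\overline{v'}e_{-b})}.
\end{equation}
\end{proposition}

\begin{proof}
Write $\beta_1,\beta_2$ for the conjugates of the variables of integration in the second factor. By
Lemma \ref{lem:crude} and \eqref{eq:Epoly}, we may take the limit for fixed $\alpha$ and $\beta$, where
Lemma \ref{lem:BBLR} applies. On our contours every $\alpha_i^*+\beta_j^*$ has modulus at least $1$, and
every shift has real part at least $-2$. If $V,V'$ are the majorants of the packets, then Lemma
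\ref{lem:euler} for the weight $VV'+2(V+V')e_{-2}$ gives
\[
\sum_{h,k}b_V(h)b_{V'}(k)\,|\cZ_{h,k}(\alpha^*;\beta^*)|\ll L^9 .
\]
So in the main term we may also fix $v$ and $v'$.

After removing the four zeta factors, $\sum_{h,k}b_v(h)\overline{b_{v'}(k)}\cZ_{h,k}(\alpha;\beta)$ is an
Euler product as in Lemma \ref{lem:euler}. Its weight is
$v\overline{v'}+v(e_{\beta_1}+e_{\beta_2})+\overline{v'}(e_{\alpha_1}+e_{\alpha_2})$, and
$c_p^\circ=(1-1/p)^4\sum_rd_3(p^r)^2p^{-r}$. Hence the sum is asymptotic to
\[
a_3L^9E(v\overline{v'})\,\frac{\prod_iE(\overline{v'}e_{\alpha_i})\prod_jE(ve_{\beta_j})}{\prod_{i,j}(\alpha_i+\beta_j)},
\]
and the same holds after swaps. Weighted by $e^{-\omega^*}$, the six terms add up to
\[
\frac{a_3L^9E(v\overline{v'})}{(\alpha_1-\alpha_2)(\beta_1-\beta_2)}
\det\bigg(\frac{E(\overline{v'}e_{\alpha_i})E(ve_{\beta_j})-e^{-\alpha_i-\beta_j}E(\overline{v'}e_{-\beta_j})E(ve_{-\alpha_i})}{\alpha_i+\beta_j}\bigg)_{i,j\le2}.
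\]
Indeed, the four mixed products in this determinant are the four single swaps, and Cauchy's determinant
formula gives the other two terms. Dividing by the denominators in \eqref{eq:R} turns the entries into
$(\varrho(\alpha_i,\beta_j)-e^{-\alpha_i-\beta_j})/(\alpha_i+\beta_j)$. It remains to integrate over
$\alpha$ and $\beta$, using $(1-e^{-a-b})/(a+b)=\int_0^1e^{-(a+b)c}\,dc$.
\end{proof}

\begin{corollary}[Brackets with a short entry]\label{cor:gram}
If $G_3$ and $H_3$ are supported in $(-\infty,\vartheta]$ for some $\vartheta<1/4$, then
\[
\big\langle[G_1,G_2,G_3],[H_1,H_2,H_3]\big\rangle_T\to\det\Big(\int_0^1G_iH_j\Big)_{i,j\le3}.
\]
\end{corollary}

\begin{proof}
Let $\mu$ be the measure $\tilde G_3(z)\,dz/2\pi i$ on the weights $e_z$ with $\Re z=3$. We have
$R_\alpha(e_z)=(z-\alpha_1)(z-\alpha_2)F_{e_z}$, so $\mu$ has length $\vartheta$. By \eqref{eq:zetaG} and
Vandermonde's determinant, $X(G_1,G_2;\mu)=[G_1,G_2,G_3]$. Treat the second bracket in the same way. For
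$v=e_z$ and $\overline{v'}=e_{z'}$,
\[
E(v\overline{v'})=\frac1{z+z'},\qquad\frac{\varrho(a,b)-1}{a+b}=-\frac{z+z'}{(z'+a)(z+b)} .
\]
So $(K_{ij})$ is a Schur complement, and
\[
E(v\overline{v'})\det(K_{ij})=\det\begin{pmatrix}\big(\int_0^1G_iH_j\big)_{i,j\le2}&\big(\int_0^\infty G_ie_{z'}\big)_{i\le2}\\[3pt]
\big(\int_0^\infty e_zH_j\big)_{j\le2}&\int_0^\infty e_ze_{z'}\end{pmatrix}.
\]
Integrating over $z$ and $z'$ replaces $e_z$ by $G_3$ and $e_{z'}$ by $H_3$.
\end{proof}

\section{An integral formula for zeta}\label{sec:formula}

A \emph{cutoff} is a smooth $\phi:\R\to[0,1]$ which vanishes on $[0,\infty)$ and equals $1$ near
$-\infty$. Then $\tilde\phi(z)=-z^{-1}\int\phi'(r)e^{zr}\,dr$ has a simple pole at $0$ with residue $1$. It
is otherwise holomorphic, and decays rapidly in every right half-plane. Fix $\phi$ and
$\frac15\le\vartheta<1$, and put
\[
y=\vartheta m-1,\qquad h_z(u)=uw'(u)(e^{-zu}-1),\qquad\psi(z)=z\tilde\phi(z)-(z\tilde\phi(z))'.
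\]
For $m\ge1$ we define $\mu_m$ and $\nu_m$ by their action on holomorphic functions $\cH$ of the weight:
\begin{align}
\int\cH\,d\mu_m&=\int_{(1)}e^{zy}\tilde\phi(z)\,\cH\big(D_m(we_z)\big)\,dz,\label{eq:mu}\\
\int\cH\,d\nu_m&=\frac1m\int_{(1)}e^{zy}\big(\psi(z)+\tilde\phi(z)\partial_\epsilon\big)
\cH\big(D_m(we_z+\epsilon h_z)\big)\Big|_{\epsilon=0}\,dz .\label{eq:nu}
\end{align}
Writing $\partial_\epsilon$ as a Cauchy integral over $|\epsilon|=1$ shows that these are packets. A majorant
is $D_mV$ with $V(u)=(1+Cu)\mathbf 1_{[0,1]}(u)$, and the same is true on any other fixed vertical line
if $C$ is large enough. As $h_0=0$, the integrand in \eqref{eq:nu} has no pole at $z=0$.

\begin{lemma}[Integral formula]\label{lem:formula}
The packets $\mu_m$ and $\nu_m$ have length $\vartheta$. For every $m_0\ge1$,
\[
1=\frac1{R_\alpha(w_{m_0})}\int R_\alpha\,d\mu_{m_0}+\int_{m_0}^\infty\frac1{R_\alpha(w_m)}\Big(\int R_\alpha\,d\nu_m\Big)dm .
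\]
\end{lemma}

\begin{proof}
The $n$-th coefficient of $F_{D_m(we_z)}$ is $b_{w_m}(n)e^{-zm\log n/L}$. The derivative
$\partial_\epsilon$ multiplies $R_\alpha$ by a Dirichlet polynomial of length $T^{1/m}$, whose coefficients
are bounded for $\Re z\ge1$. So the $n$-th coefficient of either integrand is
$\ll|z|^{-2}\exp(\Re z\,(y+1-m\log n/L))$. As $y+1=\vartheta m$, moving the contour to the right shows that
the integral vanishes for $n>T^\vartheta$.

Since $\log R_\alpha(v)$ is linear in $v$, we have
\[
P_m:=\frac1{R_\alpha(w_m)}\int R_\alpha\,d\mu_m=\int_{(1)}e^{zy}\tilde\phi(z)R_\alpha\big(D_m(we_z-w)\big)\,dz .
\]
This is continuous and piecewise smooth in $m$. Moving the contour to $\Re z=-1$ shows that $P_m\to1$ as
$m\to\infty$ with $T$ fixed. Next, $m\partial_mD_m(we_z-w)=D_m(h_z+z\partial_z(we_z))$. Therefore
\[
mR_\alpha(w_m)\,\partial_mP_m=\int_{(1)}e^{zy}\tilde\phi(z)\big(\vartheta mz+\partial_\epsilon+z\partial_z\big)
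R_\alpha\big(D_m(we_z+\epsilon h_z)\big)\Big|_{\epsilon=0}dz .
\]
Integrate the last term by parts and use $\vartheta m-y=1$. The right side becomes $m\int R_\alpha\,d\nu_m$,
and the lemma follows from $1=P_{m_0}+\int_{m_0}^\infty\partial_mP_m\,dm$.
\end{proof}

On weights with $v(0)=1$, the kernel $E(v\overline{v'})$ is a limit as $\eta\to0$ of positive multiples of
$\exp\int_\eta^\infty v\overline{v'}\,du/u$, so it is positive semidefinite. Hence there are vectors
$\mathbf e(v)$ in a Hilbert space with $\langle\mathbf e(v),\mathbf e(v')\rangle=E(v\overline{v'})$, and they
depend holomorphically on $v$. Write $\|\mu\|:=\|\int\mathbf e\,d\mu\|$. For $\kappa>0$, let
\begin{align*}
\Sigma_\kappa(\phi):={}&\int_\R e^{-\kappa r}\Big(-(1-r)\phi'(r)+\int_0^1w(u)|w'(u)|e^{\kappa u}\big(\phi(r-u)-\phi(r)\big)\,du\Big)^2dr\\
&+\int_0^1uw'(u)^2e^{\kappa u}\int_\R e^{-\kappa r}\big(\phi(r-u)-\phi(r)\big)^2\,dr\,du .
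\end{align*}

\begin{lemma}[Norms of the packets]\label{lem:norms}
We have $\|\mu_m\|^2\le E(w^2)/m$ and $\|\nu_m\|^2=m^{-3}\cN(y)$. Here $\cN:\R\to[0,\infty)$ depends only
on $\phi$, satisfies $\cN(y)\ll_Ae^{-Ay}$ for every $A>0$, and
\[
\int_\R e^{\kappa y}\cN(y)\,dy=E(w^2e_{-\kappa})\,\Sigma_\kappa(\phi).
\]
\end{lemma}

\begin{proof}
By the L\'evy--Khintchine formula, $E(w^2e_z)/E(w^2)=\exp\int w^2(e^{-zu}-1)\,du/u$ is the Laplace
transform of a random variable $U\ge0$. So \eqref{eq:E} gives
$\|\mu_m\|^2=m^{-1}E(w^2)\,\mathbb E\,\phi(U-y)^2$, which proves the first claim.

By \eqref{eq:E} again, $\|\nu_m\|^2=m^{-3}\cN(y)$ with
\[
\cN(y)=\Big\|\int_{(\sigma)}e^{zy}\mathbf s(z)\,dz\Big\|^2,\qquad
\mathbf s(z)=\big(\psi(z)+\tilde\phi(z)\partial_\epsilon\big)\mathbf e(we_z+\epsilon h_z)\big|_{\epsilon=0}.
\]
The function $\mathbf s$ is entire, so $\sigma$ is arbitrary, and this gives the decay of $\cN$. On
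$\Re z=-\kappa/2$, differentiating the kernel gives
\[
\frac{\|\mathbf s(z)\|^2}{E(w^2e_{-\kappa})}=\Big|\psi(z)+\tilde\phi(z)\int_0^1w|w'|e^{\kappa u}(e^{zu}-1)\,du\Big|^2
+\int_0^1uw'^2e^{\kappa u}\big|\tilde\phi(z)(e^{zu}-1)\big|^2du .
\]
Now $\psi(z)$ is the transform of $-(1-r)\phi'(r)$, and $\tilde\phi(z)(e^{zu}-1)$ is that of
$\phi(r-u)-\phi(r)$. Apply Plancherel's theorem first in $y$ and then in $r$.
\end{proof}

\begin{lemma}[Choice of cutoff]\label{lem:cutoff}
There is a cutoff with $\Sigma_6(\phi)<34$.
\end{lemma}

\begin{proof}
The form $\Sigma_\kappa$ is continuous with respect to $\phi'\in L^2((1+r^2)e^{-\kappa r}dr)$. So it suffices
to consider $\phi(r)=\max(1-e^{12r},0)$. Let
\[
b=\int_0^1w|w'|e^{6u}(1-e^{-12u})\,du=3\int_0^1(1-u)^2(e^{5u}+e^{-7u})\,du<6.56 .
\]
The expression squared in the first line of $\Sigma_6$ equals $(12+b-12r)e^{12r}$ for $r<0$, and lies in
$[0,b]$ for $r>0$. In the second line, $0\le\phi(r-u)-\phi(r)\le\min(1,e^{12r})$, so the inner integral is at
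most $\frac1{18}+\frac16=\frac29$. Also $\int_0^1uw'^2e^{6u}\,du=(464e^5+291)/2500<27.67$. Thus
\[
\Sigma_6(\phi)\le\frac{(12+b+\frac23)^2+\frac49}{18}+\frac{b^2}6+\frac29\cdot27.67<20.57+7.18+6.15<34 .\qedhere
\]
\end{proof}

\section{The central term}

In this section $\frac15\le\vartheta<\frac14$, and $g_1,g_2\in C_c^\infty((\vartheta,\infty))$ are real. Define
test functions $g_{j,m}$ by
\[
\tilde g_{j,m}(\alpha)=\tilde g_j(\alpha)E(w_me_{-\alpha}).
\]
The next lemma is the reason for the denominators in \eqref{eq:R}.

\begin{lemma}[Factorization]\label{lem:factor}
For fixed $m\ge1$ and $\mu\in\{\mu_m,\nu_m\}$, we have
\[
\|X(g_{1,m},g_{2,m};\mu)\|_T^2\to\|\mu\|^2\det\Big(\int_0^1g_{i,m}g_{j,m}\Big)_{i,j\le2}.
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:mean} and expand the determinant using \eqref{eq:K}. We must show that every
product containing a factor $(\varrho(a,b)-1)/(a+b)$ contributes zero. This factor is entire in $b$,
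because $v,v'$ have compact support and $\varrho(a,-a)=1$. So we may move this $b$ to the line
$\Re b=-Y$, with $Y$ large, keeping the other contours fixed. For some $\vartheta_1>\vartheta$ the $g_j$ are
supported in $[\vartheta_1,\infty)$, so on the new line
\begin{equation}\label{eq:gsmall}
\tilde g_{j,m}(b)\ll_A e^{-\vartheta_1Y}|b|^{-A}.
\end{equation}

Now multiply out the factors $\varrho-1$. Each resulting term depends on $v$ only through $E(vq)$, where $q$
is the sum of $\overline{v'}$ and at most two functions of the form $e_b-e_{-a}$. In particular
$q(u)\ll e^{Yu}$. We integrate over $\mu$ first, moving the $z$-contour in \eqref{eq:mu} or \eqref{eq:nu} to
$\Re z=Y/m$. There $|e^{zy}|=e^{\vartheta Y-Y/m}$. The weight $qD_m(we_z)$ is bounded, so \eqref{eq:Epoly}
applies to it. The derivative $\partial_\epsilon$ contributes a factor
\[
\int_0^{1/m}h_z(mu)q(u)\frac{du}u\ll e^{Y/m}.
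\]
Hence $\int E(vq)\,d\mu(v)$ is at most $e^{\vartheta Y}$ times a polynomial in $\ell(v')$ and the moduli of the
shifts. The factors $E(\overline{v'}e_a)/E(\overline{v'}e_{-b})$ are polynomially bounded too. By
\eqref{eq:gsmall}, the whole contribution is $O(e^{-(\vartheta_1-\vartheta)Y})$. Let $Y\to\infty$.
\end{proof}

Define
\[
J_m(g):=\frac1{2\pi}\int_\R\frac{|\tilde g(i\tau)|^2\,d\tau}{1+\tau^2/(9m^2)}
=\frac{3m}2\iint g(c)g(c')e^{-3m|c-c'|}\,dc\,dc' .
\]

\begin{proposition}[Central term bound]\label{prop:central}
Let $W(m)=E(w)^4m^{-4}J_m(g_1)J_m(g_2)$. Then
\[
\limsup\big\|\zeta\cdot[g_1,g_2]\big\|_T\le e^6\Big(\frac{W(8)E(w^2)}8\Big)^{1/2}
+\int_8^\infty e^{3m/4}\Big(\frac{W(m)\,\cN(\vartheta m-1)}{m^3}\Big)^{1/2}dm .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:zetaG},
\[
\zeta\cdot[g_1,g_2]=\int_{(1)}\int_{(2)}\tilde g_1(\alpha_1)\tilde g_2(\alpha_2)(\alpha_1-\alpha_2)\,
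\zeta\Big(s+\frac{\alpha_1}L\Big)\zeta\Big(s+\frac{\alpha_2}L\Big)\zeta(s)\,d\alpha_2\,d\alpha_1 .
\]
Insert Lemma \ref{lem:formula} with $m_0=8$, and use
$\zeta(s)/R_\alpha(w_m)=\Theta_m(s)E(w_me_{-\alpha_1})E(w_me_{-\alpha_2})$. This gives
\begin{equation}\label{eq:decomp}
\zeta\cdot[g_1,g_2]=\Theta_8\,X(g_{1,8},g_{2,8};\mu_8)+\int_8^\infty\Theta_m\,X(g_{1,m},g_{2,m};\nu_m)\,dm .
\end{equation}

Move the contour in \eqref{eq:nu} to $\Re z=-10$. By \eqref{eq:Epoly}, the coefficients of
$\int R_\alpha\,d\nu_m$ are $\ll e^{-2m}(m+|\alpha_1|+|\alpha_2|)^{O(1)}b_{D_mV}(n)$. Lemmas \ref{lem:sound} and
\ref{lem:crude} then show that the integrand in \eqref{eq:decomp} has norm $O(e^{-m})$, uniformly in $T$.
By Minkowski's inequality and Fatou's lemma, we may therefore take the upper limit for each $m$ separately.

By Plancherel's theorem, \eqref{eq:E} and Lemma \ref{lem:decay}, we have
$\int_\R g_{j,m}^2\le E(w)^2m^{-2}J_m(g_j)$. So the determinant in Lemma \ref{lem:factor} is at most $W(m)$.
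The result follows from Lemmas \ref{lem:sound}, \ref{lem:norms} and \ref{lem:factor}.
\end{proof}

\section{Improved moment bounds}

\begin{proof}[Proof of Theorem \ref{thm:sixth}]
We use the coordinate $x=4c-2$, while derivatives are still taken in $c$. By \eqref{eq:expand},
$[1,x,x^2]=128\,\zeta^3$. The conjectured value of its squared norm is
\[
\Omega:=\frac{128^2}{8640}=\frac{256}{135}.
\]
For small $\eta>0$, choose smooth functions $G_1$ (odd in $x$) and $G_2$ (even in $x$), bounded uniformly in
$\eta$, with
\[
(G_1,G_2)=(x,x^2)\quad\text{for }|x|\le1+\eta,\qquad
(G_1,G_2)=\big(\tfrac78\operatorname{sgn}x,\tfrac34\big)\quad\text{for }|x|\ge1+2\eta .
\]
Let $H_j^\pm=(x^j-G_j)\mathbf 1_{\pm x>0}$. By multilinearity and \eqref{eq:expand},
\begin{equation}\label{eq:split}
128\,\zeta^3=X^-+X^++\zeta\cdot[G_1',G_2'],\qquad X^\pm=[1,x,H_2^\pm]+[1,H_1^\pm,G_2].
\end{equation}
We let $T\to\infty$ and then $\eta\to0$.

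\smallskip
\emph{The outer terms.} Lemma \ref{lem:reflect} gives $\|X^+\|_T=\|X^-\|_T+o(1)$. Each $H_j^-$ is supported in
$c\le(1-\eta)/4$, so Corollary \ref{cor:gram} evaluates $\|X^-\|_T$. A Gram determinant whose first entries
are $1$ is a determinant of covariances, for $x$ uniform on $[-2,2]$. Denoting covariance by
$(\cdot,\cdot)$, we have $(x,x)=\frac43$ and $(x,G_2)=0$, and in the limit $\eta\to0$,
\begin{gather*}
(H_2^-,H_2^-)=\tfrac{7591}{11520},\qquad(x,H_2^-)=-\tfrac{21}{32},\qquad(x,H_1^-)=\tfrac{49}{192},\qquad(H_2^-,G_2)=\tfrac{95}{1152},\\
(H_1^-,H_1^-)=\tfrac{289}{3072},\qquad(G_2,G_2)=\tfrac{253}{2880},\qquad(H_1^-,G_2)=-\tfrac{25}{768}.
\end{gather*}
So $\|X^-\|_T^2$ tends to
\[
\Big(\frac43\cdot\frac{7591}{11520}-\frac{21^2}{32^2}\Big)+2\cdot\frac{49}{192}\cdot\frac{95}{1152}
+\Big(\frac{289}{3072}\cdot\frac{253}{2880}-\frac{25^2}{768^2}\Big)=0.4972\ldots<\frac12 .
\]
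In the limit, therefore,
\begin{equation}\label{eq:outer}
\|X^-\|_T+\|X^+\|_T<\sqrt2<1.03\,\Omega^{1/2}.
\end{equation}

\smallskip
\emph{The central term.} Apply Proposition \ref{prop:central} with $g_j=G_j'$, $\vartheta=\frac14-\eta$, and the
cutoff of Lemma \ref{lem:cutoff}. For $G\in L^2(\R)$ we have $J_m(G')\le9m^2\int G^2$. Applied to differences,
this shows that $W(m)\ll1$ uniformly in $\eta$, and that $J_m(g_j)$ converges as $\eta\to0$ to its value at
\[
g_1=4\big(\mathbf 1_{[-1,1]}-\tfrac18\delta_1-\tfrac18\delta_{-1}\big)(x),\qquad
g_2=8\big(x\mathbf 1_{[-1,1]}-\tfrac18\delta_1+\tfrac18\delta_{-1}\big)(x).
\]
Since $\cN$ decays superexponentially, we may let $\eta\to0$ in the bound of Proposition \ref{prop:central}.

Put $m=8\rho$ and $\lambda=1/(6\rho)$. In the variable $x$ we have
$J_m(g)=\frac1{8\lambda}\iint g(x)g(x')e^{-|x-x'|/\lambda}\,dx\,dx'$. Direct integration gives
\begin{align*}
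J_m(g_1)&=4\Big(\frac74-\lambda+\frac1{64\lambda}+\frac{e^{-2/\lambda}}\lambda\Big(\lambda+\frac18\Big)^2\Big),\\
J_m(g_2)&=16\Big(\frac5{12}-\frac{3\lambda}4+\lambda^3+\frac1{64\lambda}-\frac{e^{-2/\lambda}}\lambda\Big(\lambda+\lambda^2+\frac18\Big)^2\Big).
\end{align*}
So for $\rho\ge1$ we have $J_m(g_1)J_m(g_2)\le\frac{256}3N(\rho)=45\,\Omega N(\rho)$, where
\[
N(\rho)=\Big(\frac78-\frac1{12\rho}+\frac{3\rho}{64}+10^{-5}\Big)\Big(\frac58-\frac3{16\rho}+\frac1{144\rho^3}+\frac{9\rho}{64}\Big).
\]
Here $N(1)=0.4906\ldots<0.491$ and $6\int_1^\infty N(\rho)\rho^{-7}\,d\rho=0.5494\ldots<0.55$. Also
$E(w)^4<0.0733$ by \eqref{eq:values}. The square of the first term in Proposition \ref{prop:central} is thus at most
\[
45\cdot0.0733\cdot0.491\cdot0.2955\cdot e^{12}\,8^{-5}\,\Omega<1.55^2\,\Omega .
\]
For the second term, note that $3m/2=6y+6$ when $y=m/4-1$. By Cauchy--Schwarz, Lemmas \ref{lem:norms} and
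\ref{lem:cutoff}, and \eqref{eq:values}, its square is at most
\[
e^6\int_8^\infty\frac{W(m)}{m^3}\,dm\cdot4\int_\R e^{6y}\cN(y)\,dy
\le e^6\cdot\frac{45\cdot0.0733\cdot0.55}{6\cdot8^6}\cdot4\cdot29.9\cdot34\;\Omega<1.38^2\,\Omega .
\]

Combining these bounds with \eqref{eq:split} and \eqref{eq:outer}, we obtain
\[
\limsup\|\zeta^3\|_T^2\le(1.03+1.55+1.38)^2\cdot\frac{42}{9!}<\frac{659}{9!}.
\]
Letting $\Phi$ approximate the indicator function of $[1,2]$ and summing over a geometric progression of
values of $T$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We repeat \S\ref{sec:formula} with $kw$ in place of $w$, with $F_v$ in place of $R_\alpha(v)$, and with
$\vartheta<1$ close to $1$. All weights now have $v(0)=k$. The proofs of Lemmas \ref{lem:formula} and
\ref{lem:norms} are unchanged, except that \eqref{eq:E} gives $\|\nu_m\|^2=m^{-2-k^2}\cN(y)$. At
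$m_0=1/\vartheta$ we have $y=0$, so $\int F_v\,d\mu_{m_0}=0$. By Lemmas \ref{lem:formula} and \ref{lem:sound},
\[
|\zeta(s)|^k\le\int_{1/\vartheta}^\infty|\Theta_m(s)|^k\,|S_m(s)|\,dm,\qquad S_m=\int F_v\,d\nu_m .
\]

Since $S_m$ has length $T^\vartheta$, its mean square is given by the diagonal. Lemma \ref{lem:euler} shows that
$\sum_nb_v(n)\overline{b_{v'}(n)}/n\sim a_kL^{k^2}E(v\overline{v'})$, and the majorant $D_mV$ permits
dominated convergence. Hence
\[
\frac1{a_kTL^{k^2}}\int_T^{2T}|S_m|^2\,dt\to\|\nu_m\|^2
\]
for fixed $m$. Moving the contour in \eqref{eq:nu} to $\Re z=-10k$ shows that the left side is
$O_k(e^{-2km})$, uniformly in $T$. So Minkowski's inequality and Fatou's lemma apply as before. Put
$\kappa=3k/2$, let $\vartheta\to1$, and use Cauchy--Schwarz. This gives
\[
\limsup\frac{M_{2k}(T)}{a_kTL^{k^2}}\le\Big(\int_1^\infty e^{\kappa m/2}m^{-1-k^2/2}\cN(m-1)^{1/2}\,dm\Big)^2
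\le e^\kappa E(w^2e_{-\kappa})^{k^2}\,\Sigma_\kappa(\phi),
\]
where $\Sigma_\kappa$ is now formed with $kw$.

Let $\phi$ approach $\max(1-e^{\kappa r},0)$. Then $0\le\phi(r-u)-\phi(r)\le\min(1,e^{\kappa r})$. Using
$\int w|w'|=\frac12$ and $\int uw'^2<2$, we get for $k\ge3$ that
\[
\Sigma_\kappa(\phi)\le\Big(\sqrt{\kappa+3}+\frac{k^2e^\kappa}{\sqrt{2\kappa}}\Big)^2+\frac{4k^2e^\kappa}\kappa\le k^4e^{2\kappa}.
\]
By \eqref{eq:series} and $\kappa-1\ge k$, we have $k^2\log E(w^2e_{-\kappa})\le2k^2e^{\kappa-1}/(\kappa-1)^2\le2e^{\kappa-1}$.
So the logarithm of our bound is at most $2e^{\kappa-1}+3\kappa+4\log k$, which is less than $e^\kappa$ for $k\ge3$.
\end{proof}

\end{document}
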